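\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=2.7cm,right=2.7cm,top=3.2cm,bottom=3.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\d{{\mathrm d}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Sp{{\mathbb S}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\T{{\mathcal T}}
\def\Cl{{\mathcal C}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[No phase transition for the planar spin $O(N)$ model]{Absence of phase transition for the planar spin $O(N)$ model and its Langevin dynamics}
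\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spin $O(N)$ model on $\Z^2$ with $N\ge3$ has exactly one Gibbs measure at every positive temperature. The model is strongly mixing on rectangles, its pressure is real analytic, and all truncated correlations decay exponentially, including those of rotation invariant observables. The Langevin dynamics satisfies a log-Sobolev inequality uniformly in the volume and the boundary condition. It converges exponentially fast, from every initial configuration, to its unique stationary measure. We deduce these results from the recently established decay of the spin two-point function with free boundary conditions. They also hold for the XY model at all temperatures above the Berezinskii--Kosterlitz--Thouless point.
\end{abstract}

\subjclass[2020]{82B20, 82C22, 60H10, 60K35}
\keywords{Spin $O(N)$ model, Gibbs uniqueness, mass gap, Langevin dynamics, log-Sobolev inequality}
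\maketitle
\tableofcontents

\section{Introduction}

\subsection{Model and main results}
The spin $O(N)$ model attaches a unit vector of $\R^N$ to each lattice site. Let $\Sp\subset\R^N$ be the unit sphere and $\lambda$ its uniform probability measure. For a finite set $V\subset\Z^2$, a boundary condition $\eta\in\Sp^{\Z^2}$ and an inverse temperature $\beta>0$, the model is the probability measure
\begin{equation}\label{model}
\mu_V^\eta(\d\sigma):=\frac1{Z_V^\eta}\exp\Big(\beta\sum_{\{x,y\}\cap V\ne\emptyset}\sigma_x\cdot\sigma_y\Big)\prod_{x\in V}\lambda(\d\sigma_x)\prod_{x\notin V}\delta_{\eta_x}(\d\sigma_x),
\end{equation}
where $\{x,y\}$ ranges over nearest neighbour edges. A Gibbs measure is a probability measure on $\Sp^{\Z^2}$ whose conditional laws in finite sets are given by \eqref{model}. We write $\mu_\Lambda$ for the periodic model on a torus $\Lambda=(\Z/\mathfrak L\Z)^2$. The Langevin dynamics is
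\begin{equation}\label{langevin}
\d\sigma_x=(I-\sigma_x\sigma_x^{\mathsf T})\Big(\frac\beta2\sum_{y:y\sim x}\sigma_y\,\d t+\d\mathsf B_x\Big)-\frac{N-1}2\sigma_x\,\d t,\qquad x\in\Z^2,
\end{equation}
with independent Brownian motions $\mathsf B_x$ in $\R^N$.

Up to the substitution $\beta=4N\kappa$, $\Phi(t)=\sqrt N\sigma(t/N)$, this is the system whose large $N$ limit was studied by Ye and Zhu \cite{YZ}. In two dimensions their limiting equation has a massive Gaussian free field as a stationary measure for every $\kappa$. At finite $N$, they obtain uniqueness of the stationary measure when $\beta<(N-2)/8$ \cite[Proposition 5.7]{YZ}. Since Polyakov's work \cite{Po}, the planar model has been expected to have a single, massive phase for every $N\ge3$ and every $\beta$. Our first result confirms this. Below, $c,C>0$ depend only on $N$ and $\beta$.

\begin{theorem}\label{thm-gibbs}
Let $N\ge3$ and $\beta>0$.
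\begin{enumerate}
\item[(i)] There is exactly one Gibbs measure $\mu$. In particular, $\mu_\Lambda$ and $\mu_V^\eta$ converge to $\mu$ in the infinite volume limit, whatever the boundary conditions.
\item[(ii)] If $f$ and $g$ are bounded measurable functions of the spins in a finite set $A$ and in a set $B$, respectively, then
\[
|\Cov_\mu(f,g)|\le C|A|e^{-c\dist(A,B)}\|f\|_\infty\|g\|_\infty .
\]
\item[(iii)] If $R$ is a rectangle, $\eta$ and $\eta'$ differ only at $y\notin R$, and $f$ is a bounded measurable function of the spins in $A\subset R$, then
\[
|\mu_R^\eta(f)-\mu_R^{\eta'}(f)|\le Ce^{-c\dist(y,A)}\|f\|_\infty .
\]
\end{enumerate}
\end{theorem}

Our second result rules out any thermodynamic singularity.

\begin{theorem}\label{thm-analytic}
Let $N\ge3$ and $\beta>0$. There is $\delta>0$ such that
\[
\mu_R^\eta\Big(\exp\sum_{\{x,y\}\cap R\neq\emptyset}\Theta_{xy}(\sigma_x,\sigma_y)\Big)\ne0
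\]
for all rectangles $R$, all $\eta$, and all complex measurable functions $\Theta_{xy}$ bounded by $\delta$. The pressure $\lim|R|^{-1}\log Z_R^\eta$, taken along growing squares, is real analytic in $\beta\in(0,\infty)$.
\end{theorem}

The third result concerns the dynamics. Let $\nabla_x$ be the spherical gradient in $\sigma_x$, and let $\Ent_\nu(f):=\nu(f\log f)-\nu(f)\log\nu(f)$.

\begin{theorem}\label{thm-dyn}
Let $N\ge3$ and $\beta>0$. Let $\nu$ be $\mu$, or $\mu_\Lambda$ for any torus, or $\mu_R^\eta$ for any rectangle and boundary condition. Then every smooth local function $f$ satisfies
\begin{equation}\label{LSI}
\Ent_\nu(f^2)\le C\sum_x\nu(|\nabla_xf|^2).
\end{equation}
Moreover, if $\sigma^\eta(t)$ solves \eqref{langevin} with initial value $\eta$, then
\begin{equation}\label{ergodic}
\sup_{\eta\in\Sp^{\Z^2}}\big|\E f(\sigma^\eta(t))-\mu(f)\big|\le C_f\,e^{-ct},\qquad t\ge0 .
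\end{equation}
Hence $\mu$ is the only stationary measure of \eqref{langevin}.
\end{theorem}

The one deep input is the exponential decay of $\langle\sigma_x\cdot\sigma_y\rangle$ with free boundary conditions, recalled in Theorem \ref{input}. Two difficulties separate it from the results above.

The first is that the two-point function does not obviously control rotation invariant observables such as the energy. Symmetry is of no help here. All planar Gibbs measures are rotation invariant \cite{DS75}, yet $O(N)$-invariant ferromagnets with a nonlinear interaction can have first order transitions \cite{vES}. We use a correlation inequality, Proposition \ref{ineq}(a). It says that in arbitrary external fields orthogonal to $e_1$, the correlation of the first components dominates the covariances of all other components.

The second difficulty is that a general boundary condition is not orthogonal to $e_1$, and no monotonicity compares it with one that is. We explore the clusters of the sign of $\sigma^1$ that touch the boundary. What remains is an exact mixture of models whose fields are orthogonal to $e_1$. To see that the explored clusters are small, we compare with the free model. In a box of side $r$ this costs $e^{O(r)}$, which restricts the clusters to $O(r)$ sites. A crossing with so few sites has of order $r$ bottlenecks, and each is cut with positive probability.

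Together these arguments show that the partition function nearly factorizes between two distant sets of pinned spins (Proposition \ref{factor}). All three theorems follow from this factorization.

\begin{remark}
The proofs use only $N\ge2$ and the bound \eqref{H}. For $N=2$ this bound holds when $\beta<\beta_{\rm BKT}$, by \cite{vEL} and Ginibre's inequality \cite{Gi}. Thus Theorems \ref{thm-gibbs}--\ref{thm-dyn} hold for the XY model on that interval. We obtain no uniformity in $N$ or $\beta$, and no result in dimension three or more.
\end{remark}

\subsection{Related results and discussion}
Polyakov's prediction for the spin two-point function was proved in 2026 by OpenAI \cite{OA1} and by Ding, Huang and Yang \cite{DHY}. The latter paper also treats the magnetization under constant boundary conditions, and it leaves general boundary conditions open \cite[Remark 1.3]{DHY}. For $N=4$, the preprint \cite{OA2} shows that the periodic measures converge and that their limit has a gap in all sectors. Assuming estimates from \cite{OA2}, Pei \cite{Pe} proves decay of the spin one- and two-point functions under every boundary condition for $N\ge4$, by a method restricted to odd observables. Uniqueness of the Gibbs measure is recorded as an open conjecture by Garban and de Montgolfier \cite{GM}, even within translation invariant measures. To our knowledge it was not known at all temperatures for any $N\ge3$. Kupiainen's $1/N$ expansion \cite{Ku} applies when $N$ is large depending on $\beta/N$.

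For the dynamics, volume independent log-Sobolev inequalities and spectral gaps were known under high temperature conditions of the form $\beta\lesssim N$; see \cite{BB,LL}. Results in a whole uniqueness phase are available for the Ising model \cite{BD}, and at all couplings for planar lattice gauge theory \cite{PS}.

Several tools below come from earlier work. Proposition \ref{ineq} is derived from a zero-free property of Lee--Yang type, on the tube over the light cone considered by Lieb and Sokal \cite{LS}. They established the property for $N=2$; see also \cite{Du} for $N\le3$ and \cite{Ko} for chains. It is only an auxiliary step here, and we prove the form we need in full. The passage from zeros to Gaussian bounds is Newman's idea \cite{Ne}. The sign clusters are those of Wolff \cite{Wo}, used in \cite{CC,OA1,Pe}, and the identity \eqref{mixture} is suggested by Lupu's metric graph picture \cite{Lu}. From Proposition \ref{factor} onward we adapt known arguments: those of Martinelli, Olivieri and Schonmann for strong mixing \cite{MOS}, of Dobrushin and Shlosman for analyticity \cite{DS87}, of \cite{Ce,DPP} for the log-Sobolev inequality, and of \cite{HS,SZ} for ergodicity. Several of these were written for discrete spins, so we give the proofs.

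\subsection{Structure of the paper}
Section \ref{sec2} fixes notation and recalls the input. Section \ref{sec3} proves two correlation inequalities. Section \ref{sec4} bounds sign clusters under arbitrary boundary conditions, and Section \ref{sec5} establishes the factorization. Theorems \ref{thm-gibbs} and \ref{thm-analytic} are proved in Section \ref{sec6}, and Theorem \ref{thm-dyn} in Section \ref{sec7}.

\section*{List of Notations}
\begin{center}
\begin{tabular}{ll}
\hline
\textbf{Symbol}&\textbf{Description}\\
\hline
$\|x\|$, $\dist$ & supremum norm on $\Z^2$ and the associated distance\\
$Q_r(w)$, $S_r(w)$ & $\{x:\|x-w\|\le r\}$ and $\{x:\|x-w\|=r\}$, for an integer $r$\\
$\partial V$, $\overline V$ & sites outside $V$ with a neighbour in $V$, and $V\cup\partial V$\\
$a=(a^1,a^\perp)$ & first coordinate and remaining coordinates of a vector\\
$\lambda_b$ & probability measure on $\Sp$ proportional to $e^{b\cdot\sigma}\lambda(\d\sigma)$\\
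$\mathcal R$ & $\{\lambda_b:b\in\R^N,\,b^1=0\}\cup\{\delta_n:n\in\Sp,\,n^1=0\}$\\
$\Cl(T)$ & union of the open clusters that meet $T$\\
\hline
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec2}

\subsection{Definitions and notation}
A \emph{system} consists of a finite set $W\subset\Z^2$ and probability measures $\rho_x$, $x\in W$, on $\Sp$. Its partition function is
\[
\int e^{H_W(\sigma)}\prod_{x\in W}\rho_x(\d\sigma_x),\qquad H_W(\sigma):=\beta\sum_{\{x,y\}\subset W}\sigma_x\cdot\sigma_y,
\]
and $\langle\cdot\rangle$ denotes the corresponding expectation. Its \emph{defect set} is $\Sigma:=\{x:\rho_x\ne\lambda\}$. A spin is \emph{pinned} if $\rho_x$ is a Dirac mass. The system is \emph{free} if $\Sigma=\emptyset$, and \emph{transverse} if $\rho_x\in\mathcal R$ for all $x$.

Each site has at most four neighbours. Hence, if $X\cap\Sigma=\emptyset$, the conditional law of $\sigma_X$ given any other spins satisfies
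\begin{equation}\label{finite-energy}
e^{-8\beta|X|}\le\text{its density with respect to }\lambda^{\otimes X}\le e^{8\beta|X|}.
\end{equation}

\subsection{Decay of the free two-point function}
\begin{theorem}[{\cite[Theorem 1.1]{OA1}}]\label{input}
Let $N\ge3$ and $\beta>0$. There are $C_0,m>0$ such that the free system on any finite $W\subset\Z^2$ satisfies
\begin{equation}\label{H}
\langle\sigma_x\cdot\sigma_y\rangle\le C_0e^{-m\|x-y\|},\qquad x,y\in W.
\end{equation}
\end{theorem}
This uniform statement is reproduced in \cite[Section 1.1]{Pe}, which also derives it from \cite[Theorem 5.2]{DHY}. These sources are recent preprints. From now on we assume only $N\ge2$ and \eqref{H}.

\subsection{Sign clusters}
Given the spins of a system, declare each edge $\{x,y\}\subset W$ \emph{closed} with probability $e^{-2\beta(\sigma_x^1\sigma_y^1)_+}\ge e^{-2\beta}$ and \emph{open} otherwise, independently. Write $\P$ for the joint law and $\leftrightarrow$ for connection by open edges. In the joint density a closed edge has weight
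\begin{equation}\label{closed}
\exp\big(\beta\sigma_x^\perp\cdot\sigma_y^\perp-\beta|\sigma_x^1||\sigma_y^1|\big).
\end{equation}
The sign of $\sigma^1$ is constant on each open cluster, and reversing it on one cluster changes no edge weight. Every measure in $\mathcal R$ is invariant under $\sigma^1\mapsto-\sigma^1$. In a transverse system the cluster signs are therefore independent and uniform, given the edges and $\sigma^\perp$. In particular,
\begin{equation}\label{ES}
0\le\langle\sigma_x^1\sigma_y^1\rangle\le\P(x\leftrightarrow y).
\end{equation}

\section{Two correlation inequalities}\label{sec3}
This section proves the following proposition, which does not require \eqref{H}.

\begin{proposition}\label{ineq}
{\rm(a)} In a transverse system, for $x,y\in W$ and $u,v\in\R^N$ orthogonal to $e_1$,
\[
|\Cov(u\cdot\sigma_x,v\cdot\sigma_y)|\le|u||v|\,\langle\sigma_x^1\sigma_y^1\rangle .
\]
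{\rm(b)} In a free system, for $X\subset W$ and $z>0$,
\[
\Big\langle\prod_{x\in X}(1+z\sigma_x^1)\Big\rangle\le\exp\Big(\frac{z^2}2\sum_{x,y\in X,\,x\ne y}\langle\sigma_x^1\sigma_y^1\rangle\Big).
\]
\end{proposition}

\subsection{Zero-free polynomials}
Set $\mathsf G:=\mathrm{diag}(1,-1,\dots,-1)$ and $q(w):=w^{\mathsf T}\mathsf Gw$, and let $\Box:=q(\nabla)$. Define
\[
\Gamma:=\{a\in\R^N:a^1>|a^\perp|\},\qquad \T:=\Gamma+i\R^N .
\]
Suppose that $P$ is a polynomial and $P(w+\tau a)\ne0$ for $\re\tau\ge0$. Then $P(w+\tau a)=P(w)\prod_j(1+\zeta_j\tau)$ with $\re\zeta_j>0$. Hence, at $w$,
\begin{equation}\label{roots}
\re\partial_a\log P=\sum_j\re\zeta_j\ge0,\qquad
\re\partial_a^2\log P=-\sum_j\re(\zeta_j^2)\ge-(\re\partial_a\log P)^2 .
\end{equation}

\begin{lemma}\label{heat}
If a polynomial $P$ on $\mathbb C^N$ has no zero in $\T$, then neither has $P_s:=e^{s\Box}P$ for $s\ge0$.
\end{lemma}

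\begin{proof}
{\bf Step 1:} Fix a bound on the degree and a norm on the resulting space of polynomials. By Hurwitz's theorem, the set $\mathcal K$ of polynomials of norm one without zeros in $\T$ is compact. Let
\[
s_*:=\inf\{s\ge0:P_s(e_1)=0\text{ for some }P\in\mathcal K\}.
\]
If $s_*$ is finite, it is attained and hence positive. For $P\in\mathcal K$, $w\in\overline\T$ and $r>0$, the polynomial $\tilde P(\zeta):=P(w+r\zeta)$ has no zero in $\T$, and $\tilde P_{s/r^2}(e_1)=P_s(w+re_1)$. Thus
\begin{equation}\label{shift}
P_s\ne0\quad\text{on }re_1+\overline\T\quad\text{whenever }s<r^2s_* .
\end{equation}
It therefore suffices to prove $s_*=\infty$. Suppose instead that $P\in\mathcal K$ has degree $k$ and $P_{s_*}(e_1)=0$.

{\bf Step 2:} The top homogeneous part $\lim_{t\to\infty}t^{-k}P(t\,\cdot)$ has no zero in $\T$, again by Hurwitz's theorem. It is also the top part of every $P_s$. Let $c_0>0$ be its modulus at $e_1$. Fix $s_1<s_*$ and $r<1$ with $s_1<r^2s_*$, and put
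\[
v(s,y):=\log|P_s(e_1+iy)|,\qquad 0\le s\le s_1,\quad y\in\R^N .
\]
The polynomial $\tau\mapsto P_s(e_1+iy+\tau e_1)$ has a leading coefficient of modulus $c_0$. By \eqref{shift}, its zeros satisfy $\re\tau<-(1-r)$. Hence $v\ge\log c_0+k\log(1-r)$. At $s=0$ any $r>0$ is allowed, so $v(0,\cdot)\ge\log c_0$.

{\bf Step 3:} Let $\mathsf p:=\re\nabla\log P_s$ and $\mathsf H:=\re\nabla^2\log P_s$, both at $e_1+iy$. Then $\nabla v=-\im\nabla\log P_s$ and $\nabla^2v=-\mathsf H$, and
\[
\partial_sv=\re(\Box P_s/P_s)=\tr(\mathsf{GH})+q(\mathsf p)-q(\nabla v).
\]
By \eqref{roots}, $\mathsf p\cdot a\ge0$ and $a^{\mathsf T}\mathsf Ha\ge-(\mathsf p\cdot a)^2$ for every $a\in\Gamma$. In particular $\mathsf p\in\overline\Gamma$. Step 2 gives $\mathsf p^1\le M:=k/(1-r)$.

For $\varepsilon\in(0,1)$ let $b:=\mathsf{Gp}+\varepsilon e_1\in\Gamma$. Then $0\le\mathsf p\cdot b=q(\mathsf p)+\varepsilon\mathsf p^1\le q(b)$ and $q(b)\ge\varepsilon^2$. So $a:=b/\sqrt{q(b)}$ satisfies
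\[
q(a)=1,\qquad(\mathsf p\cdot a)^2\le q(\mathsf p)+\varepsilon M,\qquad|a|\le(2M+1)/\varepsilon .
\]
The matrix $\mathsf A:=aa^{\mathsf T}-\mathsf G$ is positive semidefinite by the reverse Cauchy--Schwarz inequality for $q$. Its trace is at most a constant $C_\varepsilon$ independent of $(s,y)$. Since $\tr(\mathsf{GH})=a^{\mathsf T}\mathsf Ha+\tr(\mathsf A\nabla^2v)$, we obtain
\begin{equation}\label{super}
\partial_sv\ge\tr(\mathsf A\nabla^2v)-|\nabla v|^2-\varepsilon M .
\end{equation}

{\bf Step 4:} Choose $\gamma>0$ with $\gamma C_\varepsilon+\gamma^2<\varepsilon$. As $v$ is bounded below, the function $v+\gamma\sqrt{1+|y|^2}+\varepsilon(M+1)s$ attains its minimum on $[0,s_1]\times\R^N$. At a minimum with $s>0$ we would have $|\nabla v|\le\gamma$, $\nabla^2v\ge-\gamma I$ and $\partial_sv\le-\varepsilon(M+1)$, contrary to \eqref{super}. The minimum is therefore attained at $s=0$. Letting $\gamma\to0$ and then $\varepsilon\to0$ gives $|P_{s_1}(e_1)|\ge c_0$. Letting $s_1\uparrow s_*$ contradicts $P_{s_*}(e_1)=0$.
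\end{proof}

For $\phi\in\R^N$ write $\hat\phi:=(\phi^1,i\phi^\perp)$. With the bilinear dot product, define
\[
F(w):=\int\exp\Big(H_W(\sigma)+\sum_{x\in W}w_x\cdot\hat\sigma_x\Big)\lambda^{\otimes W}(\d\sigma),\qquad w\in(\mathbb C^N)^W .
\]

\begin{lemma}\label{approx}
$F$ is a locally uniform limit of polynomials $F_k$ that have no zero in $\T^W$.
\end{lemma}

\begin{proof}
Let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_{N/2-1}$. Its product formula reads
\[
\int e^{\zeta\cdot\hat\sigma}\lambda(\d\sigma)=\prod_{l\ge1}\big(1+q(\zeta)/j_l^2\big),\qquad\zeta\in\mathbb C^N.
\]
If $\zeta=a+iy\in\T$ and $q(\zeta)$ is real, then $a^{\mathsf T}\mathsf Gy=0$. This forces $q(y)\le0$, so $q(\zeta)=q(a)-q(y)>0$. Hence $P^{(k)}(w):=\prod_x\prod_{l\le k}(1+q(w_x)/j_l^2)$ has no zero in $\T^W$. The product formula also gives $|P^{(k)}(w)|\le\exp\sum_x|w_x|$.

For an edge $e=\{x,y\}$, let $w+\zeta1_e$ denote $w$ with $\zeta$ added to both $w_x$ and $w_y$. Put $K_eP(w):=\E P(w+\sqrt\beta\,\hat g1_e)$, where $g$ is a standard Gaussian vector in $\R^N$. On polynomials, $K_e$ acts as $e^{\beta\Box/2}$ in the variable $\zeta$.

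Suppose that $P$ has no zero in $\T^W$, and let $w\in\T^W$. For small $\varepsilon>0$, Lemma \ref{heat} applies to $\zeta\mapsto P(w+(\zeta-\varepsilon e_1)1_e)$. Evaluating at $\zeta=\varepsilon e_1$ gives $K_eP(w)\neq0$. Thus $F_k:=\big(\prod_ee^{-\beta}K_e\big)P^{(k)}$ has no zero in $\T^W$.

Finally, $e^{-\beta}K_e$ multiplies $\exp\sum_zw_z\cdot\hat\sigma_z$ by $e^{\beta|\sigma_x+\sigma_y|^2/2-\beta}=e^{\beta\sigma_x\cdot\sigma_y}$. So $F_k\to F$ pointwise by dominated convergence. The sequence is locally bounded, hence converges locally uniformly.
\end{proof}

\subsection{Proof of Proposition \ref{ineq}}
(a) Since $\lambda_{tn}\to\delta_n$ weakly as $t\to\infty$, we may assume $\rho_z=\lambda_{b_z}$ for all $z$. We may also assume $|u|=|v|=1$. By \eqref{roots}, $\re(\overline{F_k}\,a\cdot\nabla_{w_x}F_k)\ge0$ on $\T^W$ for $a\in\overline\Gamma$. The same inequality then holds for $F$ on the closure of $\T^W$.

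Take $a=e_1\pm u$. Take $w_z=-ib_z$ for $z\ne y$ and $w_y=-ib_y+\varepsilon(e_1+v)$, with $\varepsilon>0$ small. Note that $-ib_z\cdot\hat\sigma_z=b_z\cdot\sigma_z$, and that $\langle\sigma^1_x\rangle=0$ by symmetry. We obtain
\[
0\le\re\frac{\big\langle(\sigma_x^1\pm iu\cdot\sigma_x)e^{\varepsilon(\sigma_y^1+iv\cdot\sigma_y)}\big\rangle}{\big\langle e^{\varepsilon(\sigma_y^1+iv\cdot\sigma_y)}\big\rangle}
=\varepsilon\big(\langle\sigma_x^1\sigma_y^1\rangle\mp\Cov(u\cdot\sigma_x,v\cdot\sigma_y)\big)+O(\varepsilon^2).
\]
Dividing by $\varepsilon$ and letting $\varepsilon\to0$ proves (a).

(b) For $\re z>0$, the operator $1+z\,\partial/\partial w_x^1$ preserves the class of polynomials without zeros in $\T^W$. Indeed, $P+z\partial P=zP(z^{-1}+\partial P/P)$, and the last factor has positive real part by \eqref{roots}. Apply these operators to $F_k$ for all $x\in X$, evaluate at $w\equiv e_1/k$, and let $k\to\infty$. By Hurwitz's theorem, $\pi(z):=\langle\prod_{x\in X}(1+z\sigma_x^1)\rangle$ has no zero with $\re z>0$. Since $\pi$ is even and $\pi(0)=1$, we have $\pi(z)=\prod_j(1+a_jz^2)$ with $a_j>0$. So $\pi(z)\le\exp(z^2\sum_ja_j)$ for real $z$, and $\sum_ja_j$ is the coefficient of $z^2$ in $\pi$. \qed

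\section{Sign clusters under arbitrary boundary conditions}\label{sec4}
In this section we first turn \eqref{H} into a bound on the total volume of many clusters. This bound is strong enough to survive a change of boundary condition.

\subsection{Free systems}
\begin{lemma}\label{volume}
For the free system on any finite $W\subset\Z^2$ and any nonempty $T\subset W$,
\[
\P(|\Cl(T)|\ge n)\le e^{C|T|-cn},\qquad n\ge0 .
\]
\end{lemma}

\begin{proof}
{\bf Step 1:} Let $K$ be a large integer and $z:=e^{mK/4}$. Let $X\subset W$ consist of $k$ sites at mutual distances at least $K$. By Proposition \ref{ineq}(b) and \eqref{H},
\[
\Big\langle\prod_{x\in X}(1+z\sigma_x^1)\Big\rangle\le e^k .
\]
Average the left side over the cluster signs first. A cluster $D$ contributes the factor
\[
\sum_{I\subset X\cap D,\ |I|\text{ even}}\ \prod_{x\in I}z|\sigma_x^1|\ \ge\ \max\Big(1,\ z^{-1}\prod_{x\in X\cap D}z|\sigma_x^1|\Big).
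\]
If $X\subset\Cl(T)$, then at most $|T|$ clusters meet $X$. With $\Pi:=\prod_{x\in X}|\sigma_x^1|$, it follows that
\[
\E[\Pi;X\subset\Cl(T)]\le e^kz^{|T|-k}.
\]
By \eqref{finite-energy}, $\E[\Pi^{-1/2}]\le C^k$. H\"older's inequality now gives
\begin{equation}\label{points}
\P(X\subset\Cl(T))\le\E[\Pi;X\subset\Cl(T)]^{1/3}\,\E[\Pi^{-1/2}]^{2/3}\le C_1^kz^{(|T|-k)/3},
\end{equation}
with $C_1$ independent of $K$.

{\bf Step 2:} Suppose $|\Cl(T)|\ge4K^2k$. We build a set $X\subset\Cl(T)$ as in Step 1, one site at a time. While $|X|<k$, some site of $\Cl(T)$ is at distance at least $K$ from $X$. Follow an open path from that site to $T$. The path contains either a site at distance exactly $K$ from $X$, or a site of $T$ at distance at least $K$ from $X$. Add that site to $X$.

The final $X$ is the vertex set of a forest with roots in $T$ and edges of length $K$. There are at most $2^{|T|}$ choices of roots. Given the roots, visit the vertices in breadth first order and record which of the $8K$ sites at distance $K$ are children. This yields a binary word of length $8Kk$ with at most $k$ ones, and there are at most $(8eK)^k$ such words. By \eqref{points},
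\[
\P(|\Cl(T)|\ge4K^2k)\le(2z^{1/3})^{|T|}\big(8eKC_1z^{-1/3}\big)^k .
\]
Fix $K$ so large that the last bracket is at most $e^{-1}$.
\end{proof}

\subsection{Systems with few defects}
In the next lemma the measures $\rho_x$ on the defect set are arbitrary, and nothing is assumed outside $Q_r(w)$.

\begin{lemma}\label{defects}
For every $M$ there are $M',c_M>0$ with the following property. If $w\in\Z^2$, $r\ge1$, and a system satisfies $|\Sigma\cap Q_r(w)|\le Mr$, then
\begin{align}
\P\big(|Q_r(w)\cap\Cl(\Sigma\cup S_r(w))|>M'r\big)&\le e^{-r},\label{thin}\\
\P\big(w\leftrightarrow S_r(w)\big)&\le2e^{-c_Mr}.\label{arm}
\end{align}
\end{lemma}

\begin{proof}
We omit the centre $w$ from the notation. Let $\Sigma':=(\Sigma\cap Q_r)\cup(W\cap S_r)$ and $U:=(W\cap Q_r)\setminus\Sigma'$. Then $|\Sigma'|\le(M+8)r$, and every edge of $W$ leaving $U$ ends in $\Sigma'$. Given the spins outside $U$, the law of the spins and edges in $U$ therefore has density at most $e^{8\beta|\Sigma'|}$ with respect to the free system on $U$. A site of $U$ that is connected to $\Sigma\cup S_r$ is connected within $U$ to $T:=U\cap\partial\Sigma'$, and $|T|\le4|\Sigma'|$. By Lemma \ref{volume}, the probability in \eqref{thin} is at most $e^{C(M+8)r-cM'r}$. This proves \eqref{thin} for large $M'$.

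For $0\le j<r$, let $X_j$ be the set of sites of $S_j$ connected to $w$ within $Q_j$. Say that step $j$ is \emph{blocked} if all edges from $X_j$ to $S_{j+1}$ are closed. Given all spins and the edges in $Q_j$, this has probability at least $e^{-8\beta|X_j|}$.

Suppose that $w\leftrightarrow S_r$ and that the event in \eqref{thin} fails. Then no step is blocked, and $\sum_j|X_j|\le M'r$. So at least $r/2$ steps have $|X_j|\le2M'$. Revealing the edges in $Q_1,Q_2,\dots$ in turn, we see that this has probability at most $(1-e^{-16\beta M'})^{r/2}$. This proves \eqref{arm}.
\end{proof}

\section{Factorization of the partition function}\label{sec5}
In this section we combine the results of Sections \ref{sec3} and \ref{sec4}.

\subsection{Transverse systems}
\begin{lemma}\label{cross}
Fix a transverse system and sites $x\ne y$. For $\nu,\nu'\in\mathcal R$, let $Y(\nu,\nu')$ be the partition function with $\rho_x,\rho_y$ replaced by $\nu,\nu'$. Suppose that $\P(x\leftrightarrow y)\le\delta$ in all these systems, where $\delta\in(0,1]$. Then
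\[
\Big|\log\frac{Y(\nu,\nu')Y(\lambda,\lambda)}{Y(\nu,\lambda)Y(\lambda,\nu')}\Big|\le C\delta^{1/5}.
\]
\end{lemma}

\begin{proof}
If $\nu=\lambda_b$ and $\nu'=\lambda_{b'}$, the logarithm equals
\[
\int_0^1\!\!\int_0^1\Cov_{\lambda_{sb},\lambda_{s'b'}}(b\cdot\sigma_x,b'\cdot\sigma_y)\,\d s\,\d s'.
\]
By Proposition \ref{ineq}(a) and \eqref{ES}, its modulus is at most $|b||b'|\delta$.

In general we truncate the fields. Write $\lambda_{\infty n}:=\delta_n$. For $n\in\Sp$ and $1\le t\le s\le\infty$, Laplace's method gives $\int|\sigma-n|\,\d\lambda_{sn}\le Ct^{-1/2}$. Hence
\[
\Big|\log\int e^{u\cdot\sigma}\lambda_{sn}(\d\sigma)-u\cdot n\Big|\le Ct^{-1/2}\qquad\text{for }|u|\le4\beta .
\]
The measure at $x$ enters $Y$ only through such an integral, with $u=\beta\sum_{z\sim x}\sigma_z$. So replacing $\lambda_{sn}$ by $\lambda_{tn}$ at $x$ changes $\log Y$ by at most $Ct^{-1/2}$, and likewise at $y$. This gives the bound $t^2\delta+Ct^{-1/2}$. Choose $t=\delta^{-2/5}$.
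\end{proof}

Next we observe that a closed edge acts as a random transverse field. Let $h\ge0$, let $\tau$ be the hitting time of $h$ by a real Brownian motion started at $0$, and let $g$ be an independent standard Gaussian vector in $\R^{N-1}$. Since $(\sigma^1)^2=1-|\sigma^\perp|^2$ on $\Sp$,
\begin{equation}\label{mixture}
e^{-h|\sigma^1|}=\E\,e^{-\tau(\sigma^1)^2/2}=\E\big[e^{-\tau/2}e^{\sqrt\tau\,g\cdot\sigma^\perp}\big].
\end{equation}

\subsection{Arbitrary pinned spins}
\begin{proposition}\label{factor}
For every $M$ there are $c_*,C_*>0$ with the following property. Let $A,B$ be disjoint nonempty subsets of a finite set $W\subset\Z^2$. Assume that $|(A\cup B)\cap Q_r(w)|\le Mr$ for all $w\in\Z^2$ and $r\ge1$, and that
\[
\varepsilon:=C_*\sum_{a\in A}\sum_{b\in B}e^{-c_*\|a-b\|}\le1 .
\]
Let $Z(\xi,\eta)$ be the partition function on $W$ with $\sigma_A$ pinned to $\xi$, $\sigma_B$ pinned to $\eta$, and no other defects. Then for all $\xi,\xi'\in\Sp^A$ and $\eta,\eta'\in\Sp^B$,
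\[
\Big|\log\frac{Z(\xi,\eta)Z(\xi',\eta')}{Z(\xi,\eta')Z(\xi',\eta)}\Big|\le\varepsilon .
\]
\end{proposition}

\begin{proof}
Constants in this proof may depend on $M$. Put $d_A:=\dist(\cdot,A)$, $d_B:=\dist(\cdot,B)$ and $\ell:=\max(d_A,d_B)$. We call a quantity \emph{negligible} if its modulus is at most $C\sum_{w\in\Z^2}e^{-c\ell(w)}$. We have
\[
\sum_we^{-c\ell(w)}\le\sum_{a,b}\sum_we^{-c(\|w-a\|+\|w-b\|)/2}\le C\sum_{a,b}e^{-c\|a-b\|/4}.
\]
So, with $c_*$ small and then $C_*$ large, each negligible quantity below is at most $\varepsilon/20$. We can also ensure that $\varepsilon\le1$ forces $\dist(A,B)\ge100$, so that $\ell\ge50$ everywhere.

{\bf Step 1:} We identify the typical clusters. Take $M'$ from Lemma \ref{defects}. Let $\mathscr A$ be the family of sets $D$ with $A\subset D\subset W$ such that
\begin{enumerate}
\item[(i)] $d_A\le d_B/4$ on $D$;
\item[(ii)] $|D\cap Q_r(w)|\le M'r$ for all $w\in\Z^2$ and all $r\ge\ell(w)/4$.
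\end{enumerate}
Define $\mathscr B$ by exchanging $A$ and $B$. These families do not depend on $\xi,\eta$.

If $w\in\Cl(A)$ violates (i), then $d_A(w)\ge\ell(w)/4$ and $w\leftrightarrow S_{d_A(w)}(w)$. We sum \eqref{arm} over such $w$, and \eqref{thin} over the pairs $(w,r)$ in (ii). Uniformly in $\xi,\eta$, this shows that
\begin{equation}\label{good}
1-\P\big(\Cl(A)\in\mathscr A,\ \Cl(B)\in\mathscr B\big)\quad\text{is negligible.}
\end{equation}

{\bf Step 2:} We decouple transverse defects near $D\in\mathscr A$ from those near $E\in\mathscr B$. In the rest of the proof, closures and boundaries are taken inside $W$. By (i), on $\overline D$ we have $d_A\le(d_B+5)/4\le d_B/2$. Hence $d_B-d_A\ge\ell/2$ on $\overline D$, and similarly $d_B-d_A\le-\ell/2$ on $\overline E$. This function is $2$-Lipschitz. So $\overline D\cap\overline E=\emptyset$, and
\begin{equation}\label{far}
r:=\|x-y\|\ge\ell(x)/4\qquad\text{for }x\in\overline D,\ y\in\overline E .
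\end{equation}
By (ii), $|(\overline D\cup\overline E)\cap Q_r(x)|\le5|(D\cup E)\cap Q_{r+1}(x)|\le20M'r$. Apply \eqref{arm} with $20M'$ in place of $M$. It gives $\P(x\leftrightarrow y)\le2e^{-c\|x-y\|}$ in every system on $W$ whose defect set lies in $\overline D\cup\overline E$.

For $\rho\in\mathcal R^{\overline D}$ and $\rho'\in\mathcal R^{\overline E}$, let $Y(\rho,\rho')$ be the partition function on $W$ with these measures, and with $\lambda$ elsewhere. Switch from $\lambda$ to $\rho$ one site at a time, and likewise for $\rho'$. This expresses the logarithm below as a double telescoping sum, with one term as in Lemma \ref{cross} for each pair $(x,y)$. Therefore
\begin{equation}\label{decouple}
\Big|\log\frac{Y(\rho,\rho')Y(\lambda,\lambda)}{Y(\rho,\lambda)Y(\lambda,\rho')}\Big|\le C\sum_{x\in\overline D}\sum_{y\in\overline E}e^{-c\|x-y\|/5}.
\end{equation}
By \eqref{far} the right side is negligible, uniformly in $D,E,\rho,\rho'$.

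{\bf Step 3:} We remove the clusters. The event $\Cl(A)=D$ means that every site of $D$ is connected to $A$ within $D$, and that all edges leaving $D$ are closed. No edge joins $D$ to $E$. With $U:=W\setminus(D\cup E)$, integration over the spins and edges in $D$ and $E$ gives
\[
Z(\xi,\eta)\,\P(\Cl(A)=D,\ \Cl(B)=E)=\int f_D^\xi\,f_E^\eta\,e^{H_U}\,\d\lambda^{\otimes U}.
\]
Here, by \eqref{closed},
\[
f_D^\xi(\sigma)=\int\prod_{x\in D,\ y\in\partial D,\ x\sim y}e^{\beta\sigma_x^\perp\cdot\sigma_y^\perp-\beta|\sigma_x^1||\sigma_y^1|}\ \mathsf m_D^\xi(\d\sigma_D),
\]
where the positive measure $\mathsf m_D^\xi$ depends only on $D$ and $\xi$. The function $f_E^\eta$ has the same form.

By \eqref{mixture}, $f_D^\xi$ is a positive mixture of functions $\prod_{y\in\partial D}e^{b_y\cdot\sigma_y}$ with $b_y^1=0$. Let $n_y$ be the number of neighbours of $y$ in $D$. Up to a positive constant depending only on $D$ and $b$, such a function is reproduced by the choice
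\[
\rho_x=\delta_{e_2}\quad(x\in D),\qquad\rho_y=\lambda_{b_y-\beta n_ye_2}\quad(y\in\partial D).
\]
Hence there are positive measures $\pi_D^\xi$ on $\mathcal R^{\overline D}$ and $\pi_E^\eta$ on $\mathcal R^{\overline E}$, depending only on the indicated data, such that
\[
Z(\xi,\eta)\,\P(\Cl(A)=D,\ \Cl(B)=E)=\iint Y(\rho,\rho')\,\pi_D^\xi(\d\rho)\,\pi_E^\eta(\d\rho').
\]

{\bf Step 4:} Define
\[
\phi(\xi):=\sum_{D\in\mathscr A}\int Y(\rho,\lambda)\,\pi_D^\xi(\d\rho),\qquad
\psi(\eta):=\sum_{E\in\mathscr B}\int\frac{Y(\lambda,\rho')}{Y(\lambda,\lambda)}\,\pi_E^\eta(\d\rho').
\]
Sum the identity of Step 3 over $\mathscr A\times\mathscr B$, and use \eqref{good} and \eqref{decouple}. We find that $Z(\xi,\eta)$ and $\phi(\xi)\psi(\eta)$ agree up to a factor $e^{\pm\varepsilon/4}$. In particular $\phi$ and $\psi$ are positive and finite. They cancel in the cross ratio, which proves the claim.
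\end{proof}

\section{Gibbs measure and pressure}\label{sec6}
In this section we estimate the effect of a single boundary spin, and then prove Theorems \ref{thm-gibbs} and \ref{thm-analytic}. A \emph{line} means a row or a column of $\Z^2$.

\subsection{Influence of one boundary spin}
\begin{proposition}\label{influence}
For every $p\in\mathbb N$ there are $c_p,C_p>0$ with the following property. Let $V$ be finite, $y\notin V$ and $r\ge1$. Suppose that $\partial V\cap Q_r(y)$ is covered by $p$ lines, and that $\eta,\eta'$ differ only at $y$. Then the marginals of $\mu_V^\eta$ and $\mu_V^{\eta'}$ on $V\setminus Q_{r-1}(y)$ have a relative density whose logarithm is at most $C_pe^{-c_p\sqrt r}$ in modulus.
\end{proposition}

\begin{proof}
All squares are centred at $y$. We have $\d\mu_V^{\eta'}/\d\mu_V^\eta=h/\mu_V^\eta(h)$ on $\Sp^V$, where
\[
h:=\exp\Big(\beta\sum_{x\in V,\,x\sim y}\sigma_x\cdot(\eta'_y-\eta_y)\Big)\in[e^{-8\beta},e^{8\beta}].
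\]
We may therefore assume that $r$ is large.

For $j\ge2$ set $V_j:=V\cap Q_{j-1}$ and $h_j(\zeta):=\mu_{V_j}^\zeta(h)$, where $\zeta=\eta$ outside $V$. Then $h_j$ depends only on the spins in $V\cap S_j$. For $k>j$ we have $h_k(\zeta)=\mu_{V_k}^\zeta(h_j)$, so the oscillation $\osc h_j$ is nonincreasing in $j$. The density in the statement is $h_r/\mu_V^\eta(h_r)$. It thus suffices to bound $\osc h_r$.

Let $s:=\lceil\sqrt r\rceil$. Call $j\in\{s,2s,\dots\}$ \emph{good} if $k:=j+s\le r$ and $|j-\dist(y,l)|\ge s$ for each of the $p$ lines $l$. Each line excludes at most two values, so there are at least $\sqrt r/2-2p-2$ good values.

Fix a good $j$ and an integer $K\le s$. Let $B:=\partial V_k$, which lies in the union of $S_k$ and the $p$ lines. Let $A$ consist of the sites of $V\cap S_j$ at distance at least $K$ from all $p$ lines. Each side of $S_j$ is at distance at least $s$ from $S_k$ and from those lines that are parallel to it. Each of the other lines is perpendicular to that side. Consequently
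\[
|(V\cap S_j)\setminus A|\le8pK,\qquad
\sum_{a\in A}\sum_{b\in B}e^{-c_*\|a-b\|}\le C\big(e^{-c_*K/2}+re^{-c_*s/2}\big),
\]
with $C$ depending on $p$. The set $A\cup B$ is covered by $p+8$ lines. Hence Proposition \ref{factor} applies on $W=\overline{V_k}$ with $M=3(p+8)$, once $K$ is a large constant and $r$ is large.

The density of $\sigma_A$ under $\mu_{V_k}^\zeta$ is proportional to $Z(\cdot,\zeta_B)$. So it changes by a factor at most $e$ when $\zeta$ changes; this is trivial if $A$ is empty. By \eqref{finite-energy}, the conditional density of the remaining spins of $V\cap S_j$ changes by a factor at most $e^{128\beta pK}$. Any two of the laws of $\sigma_{V\cap S_j}$ are therefore at total variation distance at most $1-\alpha$, where $\alpha:=e^{-1-128\beta pK}$. It follows that $\osc h_{j+s}\le(1-\alpha)\osc h_j$. Multiplying over the good values of $j$ completes the proof.
\end{proof}

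The bound on $\osc h_r$ involves only $Q_r(y)$. Hence the proposition also holds on a large torus, provided that $r\le\mathfrak L/4$.

\subsection{Uniqueness and exponential mixing}\label{sec6.2}
Tile $\Z^2$ by blocks of side $L$. Let $\mathcal V$ be the class of sets $R\cap U$, where $R$ is a rectangle and $U$ is a union of blocks. For $V\in\mathcal V$ and $y\notin V$, the set $\partial V\cap Q_L(y)$ is covered by $16$ lines.

Let $\Delta$ be the union of the block of $y$ and the eight blocks around it, so that $Q_L(y)\subset\Delta\subset Q_{2L}(y)$. Put
\[
V':=V\setminus\Delta\in\mathcal V,\qquad I:=V\cap\partial V'.
\]
Then $y\notin\partial V'$, $|I|\le12L$ and $I\subset\Delta\setminus Q_{L-1}(y)$. By Proposition \ref{influence} we can fix $L$ so that, whenever $\eta,\eta'$ differ only at $y$,
\begin{equation}\label{block}
|\mu_V^\eta(g)-\mu_V^{\eta'}(g)|\le\frac1{200L}\sup_{\sigma,\sigma'}|g(\sigma)-g(\sigma')|
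\end{equation}
for every bounded complex function $g$ of $\sigma_I$.

\begin{proof}[Proof of Theorem \ref{thm-gibbs}]
Let $\varphi(n)$ be the supremum of $|\mu_V^\eta(f)-\mu_V^{\eta'}(f)|$ over $V,y,\eta,\eta'$ as above and over measurable $f:\Sp^{\Z^2}\to[0,1]$ that do not depend on the spins in $Q_n(y)$.

Let $n\ge2L$. We may replace $f$ by $g(\sigma):=\mu_{V'}^\sigma(f)$. This function does not depend on $\sigma_y$, and within $V$ it depends only on $\sigma_I$. Changing one spin in $I$ changes $g$ by at most $\varphi(n-2L)$. By \eqref{block}, $\varphi(n)\le\frac12\varphi(n-2L)$. Hence $\varphi(n)\le Ce^{-cn}$, which proves (iii) for every $V\in\mathcal V$.

Now let $f$ be a function of $\sigma_A$, with $A\subset V\in\mathcal V$. Changing the boundary spins one at a time gives
\begin{equation}\label{weak}
\sup_{\eta,\eta'}|\mu_V^\eta(f)-\mu_V^{\eta'}(f)|\le C\|f\|_\infty\sum_{y\in\partial V}e^{-c\dist(y,A)}.
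\end{equation}
For $V=Q_n(0)$ the right side tends to zero, so there is at most one Gibbs measure. Limit points of the finite volume measures exist by compactness and are Gibbs measures. This proves (i).

For (ii) we may assume $n:=\dist(A,B)>L$. Let $V$ be the union of the blocks that meet $\{x:\dist(x,A)\le n-L\}$. Then $V\cap B=\emptyset$, so $\Cov_\mu(f,g)=\Cov_\mu(\mu_V^{\,\cdot}(f),g)$. The sum in \eqref{weak} is at most $C|A|e^{-cn/2}$, and (ii) follows.
\end{proof}

\subsection{Analyticity}
\begin{proof}[Proof of Theorem \ref{thm-analytic}]
Put $\mathcal Z_V(\eta):=\mu_V^\eta\big(\exp\sum_{e\cap V\ne\emptyset}\Theta_e\big)$ and $\varepsilon:=1/(100L)$. Choose $\delta$ with $e^{36L^2\delta}-1\le\varepsilon/10$. We prove by induction on $|V|$ that, for $V\in\mathcal V$,
\[
\mathcal Z_V\ne0,\qquad|\mathcal Z_V(\eta')/\mathcal Z_V(\eta)-1|\le\varepsilon\quad\text{if $\eta,\eta'$ differ at one site }y .
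\]
This is clear for $V=\emptyset$. Otherwise it is enough to consider $y\in\partial V$, and then the set $V'$ of Section \ref{sec6.2} is strictly smaller than $V$.

Let $\Xi$ be the sum of $\Theta_e$ over the edges that meet $V$ but not $V'$. There are at most $36L^2$ of them, so $|e^\Xi-1|\le\varepsilon/10$. Let $g(\sigma):=\mathcal Z_{V'}(\sigma)/\mathcal Z_{V'}(\eta)$. Under both boundary conditions this is the same function of $\sigma_I$. By the induction hypothesis, $|g-1|\le(1+\varepsilon)^{12L}-1\le0.13$. Conditioning on the spins outside $V'$ gives
\[
a:=\frac{\mathcal Z_V(\eta)}{\mathcal Z_{V'}(\eta)}=\mu_V^\eta(e^\Xi g),\qquad
a':=\frac{\mathcal Z_V(\eta')}{\mathcal Z_{V'}(\eta)}=\mu_V^{\eta'}(e^\Xi g).
\]
Thus $|a-1|\le1/2$. By \eqref{block}, $|a-a'|\le0.26\cdot\varepsilon/2+2\cdot1.13\cdot\varepsilon/10\le\varepsilon/2$. This completes the induction.

Now take $\Theta_{xy}=z\,\sigma_x\cdot\sigma_y$ with $|z|<\delta$. The functions $|R|^{-1}\log\mathcal Z_R(\eta)$ are holomorphic in $z$, vanish at $0$, and have real part at most $4\delta$. They therefore form a locally bounded family. For real $z$ they converge, along squares, to the difference of the pressures at $\beta+z$ and $\beta$. By Vitali's theorem the limit is analytic.
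\end{proof}

\section{Langevin dynamics and stationary measure}\label{sec7}
This section is devoted to Theorem \ref{thm-dyn}.

\subsection{The log-Sobolev inequality}
{\bf Step 1:} We start from the two-block inequality of \cite{Ce,DPP}. Let $\nu=\mu_V^\eta$ and $V=V_1\cup V_2$. Let $\mathcal F_i$ be generated by the spins in $V\setminus V_i$. Suppose that
\begin{equation}\label{two-block-hyp}
|\nu(g\,|\,\mathcal F_2)-\nu(g)|\le\varepsilon\,\nu(|g|)\qquad\text{for all bounded $\mathcal F_1$-measurable }g .
\end{equation}
Let $f$ be a bounded positive function with $\nu(f)=1$, and put $f_i:=\nu(f|\mathcal F_i)$. The entropy inequality gives
\[
\Ent_\nu f_1+\Ent_\nu f_2=\nu(f\log(f_1f_2))\le\Ent_\nu f+\log\nu(f_1f_2).
\]
By \eqref{two-block-hyp} and Pinsker's inequality,
\[
\nu(f_1f_2)-1=\nu\big((f_1-1)(f_2-1)\big)\le\varepsilon\,\nu(|f-1|)^2\le2\varepsilon\Ent_\nu f .
\]
The chain rule for entropy then yields
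\begin{equation}\label{two-block}
(1-2\varepsilon)\Ent_\nu f\le\sum_{i=1,2}\int\Ent_{\mu_{V_i}^\sigma}(f)\,\nu(\d\sigma).
\end{equation}
This extends to bounded $f\ge0$ by approximation and homogeneity.

Suppose now that $\partial V_2$ is covered by four lines and that $\dist(V\setminus V_1,V\setminus V_2)\ge s$. Apply Proposition \ref{influence} in $V_2$ to each spin of $V\cap\partial V_2$ in turn. This gives \eqref{two-block-hyp} with $\varepsilon=\exp(C|V|e^{-c\sqrt s})-1$.

{\bf Step 2:} Let $\gamma(a,b)$ be the best constant in \eqref{LSI} over all rectangles of width at most $a$ and height at most $b$, and all boundary conditions. It is finite by the log-Sobolev inequality on $\Sp$, tensorization and the bounded perturbation lemma of \cite{HS}.

Let $n$ be large, $s:=\lfloor\sqrt n\rfloor$ and $k:=\lfloor s/2\rfloor$. Consider $V=[1,a]\times J$ with $n<a\le3n/2$ and $|J|\le b\le3n/2$. For $0\le i<k$, take
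\[
V_1=[1,n-is]\times J,\qquad V_2=[n-(i+1)s+1,a]\times J .
\]
Both sets have width at most $n$, and the overlaps $V_1\cap V_2$ are disjoint for different $i$. Averaging \eqref{two-block} over $i$ gives
\[
\gamma(3n/2,b)\le\frac{1+1/k}{1-2\varepsilon}\,\gamma(n,b)\le(1+Cn^{-1/2})\,\gamma(n,b).
\]
The same holds with the two directions exchanged. Hence $\gamma(3n/2,3n/2)\le(1+Cn^{-1/2})^2\gamma(n,n)$. Iterating over geometrically growing $n$ shows that $\gamma$ is bounded. This proves \eqref{LSI} for rectangles, and for $\mu$ by passing to the limit.

{\bf Step 3:} On a large torus, let $V_1,V_2$ be the complements of two columns at distance at least $\mathfrak L/4$. Step 1 gives \eqref{two-block} with $\varepsilon\le1/4$. Split each of the two cylinders in the same way, using two rows. The resulting sets are squares, to which Step 2 applies. The finitely many small tori are covered by the perturbation lemma. This completes the proof of \eqref{LSI}.

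\subsection{Convergence to the stationary measure}
Equation \eqref{langevin} is well posed by \cite[Proposition 4.1]{YZ}. Fix $\eta$ and write $Q:=Q_n(0)$. Let $\tilde\sigma$ solve \eqref{langevin} in $Q$, with the same noise and initial value $\eta$, and with the spins outside $Q$ frozen at $\eta$. This process is reversible for $\mu_Q^\eta$.

The coefficients are Lipschitz on products of spheres. Therefore $D_x(t):=\E|\sigma^\eta_x(t)-\tilde\sigma_x(t)|^2$ satisfies $D_x'\le C(D_x+\sum_{y\sim x}D_y)$ for $x\in Q$, and $D_x\le4$ for all $x$. Gronwall's inequality, applied to $\sum_{x\in Q}e^{-2\|x\|}D_x$, yields
\begin{equation}\label{speed}
|\E f(\sigma^\eta(t))-\E f(\tilde\sigma(t))|\le C_fe^{C_2t-n/2}.
\end{equation}

By Girsanov's theorem, the law of $\tilde\sigma(1)$ has relative entropy at most $C|Q|$ with respect to the time one law of independent spherical Brownian motions started at $\eta$. The latter law has density at most $e^{C|Q|}$ with respect to $\mu_Q^\eta$. So the law of $\tilde\sigma(1)$ has relative entropy at most $C|Q|$ with respect to $\mu_Q^\eta$. By \eqref{LSI}, this entropy decays exponentially at a rate independent of $n$ and $\eta$. Pinsker's inequality and \eqref{weak} then give, for $t\ge1$,
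\begin{equation}\label{relax}
|\E f(\tilde\sigma(t))-\mu(f)|\le C_f\big(ne^{-ct}+e^{-cn}\big).
\end{equation}
Taking $n=\lceil(2C_2+2)t\rceil$ in \eqref{speed} and \eqref{relax} proves \eqref{ergodic}.

Integrating \eqref{ergodic} against any stationary measure shows that this measure equals $\mu$. Conversely, $\mu$ is invariant for each process $\tilde\sigma$ because it is a Gibbs measure. Letting $n\to\infty$ in \eqref{speed} shows that it is stationary for \eqref{langevin}. This proves Theorem \ref{thm-dyn}. \qed

\begin{thebibliography}{99}
\bibitem{BB} R. Bauerschmidt and T. Bodineau, A very simple proof of the LSI for high temperature spin systems, \emph{J. Funct. Anal.} 276 (2019).
\bibitem{BD} R. Bauerschmidt and B. Dagallier, Log-Sobolev inequality for near critical Ising models, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{CC} M. Campbell and L. Chayes, The isotropic $O(3)$ model and the Wolff representation, \emph{J. Phys. A} 31 (1998).
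\bibitem{Ce} F. Cesi, Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields, \emph{Probab. Theory Related Fields} 120 (2001).
\bibitem{DPP} P. Dai Pra, A. M. Paganoni and G. Posta, Entropy inequalities for unbounded spin systems, \emph{Ann. Probab.} 30 (2002).
\bibitem{DHY} J. Ding, F. Huang and P. Yang, Exponential decay for the two-dimensional Heisenberg model, arXiv:2611.04908.
\bibitem{DS75} R. L. Dobrushin and S. B. Shlosman, Absence of breakdown of continuous symmetry in two-dimensional models of statistical physics, \emph{Comm. Math. Phys.} 42 (1975).
\bibitem{DS87} R. L. Dobrushin and S. B. Shlosman, Completely analytical interactions: constructive description, \emph{J. Stat. Phys.} 46 (1987).
\bibitem{Du} F. Dunlop, Analyticity of the pressure for Heisenberg and plane rotator models, \emph{Comm. Math. Phys.} 69 (1979).
\bibitem{vEL} D. van Engelenburg and M. Lis, An elementary proof of phase transition in the planar XY model, \emph{Comm. Math. Phys.} 399 (2023).
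\bibitem{vES} A. C. D. van Enter and S. B. Shlosman, First-order transitions for $n$-vector models in two and more dimensions: rigorous proof, \emph{Phys. Rev. Lett.} 89 (2002).
\bibitem{GM} C. Garban and N. de Montgolfier, Regularity theory for lattice based harmonic maps and low temperature Gibbs measures of the spin-$O(N)$ model, arXiv:2610.16833.
\bibitem{Gi} J. Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} 16 (1970).
\bibitem{HS} R. Holley and D. Stroock, Logarithmic Sobolev inequalities and stochastic Ising models, \emph{J. Stat. Phys.} 46 (1987).
\bibitem{Ko} Y. Kozitsky, The Lee--Yang property of isotropic vector ferromagnets and lattice fields, arXiv:2603.18675.
\bibitem{Ku} A. J. Kupiainen, On the $1/n$ expansion, \emph{Comm. Math. Phys.} 73 (1980).
\bibitem{LL} J. Leake and A. Li, Beyond the Bochner method: optimal spectral gaps for block dynamics of spin systems like the $O(N)$ model, arXiv:2611.05228.
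\bibitem{LS} E. H. Lieb and A. D. Sokal, A general Lee--Yang theorem for one-component and multicomponent ferromagnets, \emph{Comm. Math. Phys.} 80 (1981).
\bibitem{Lu} T. Lupu, From loop clusters and random interlacements to the free field, \emph{Ann. Probab.} 44 (2016).
\bibitem{MOS} F. Martinelli, E. Olivieri and R. H. Schonmann, For 2-D lattice spin systems weak mixing implies strong mixing, \emph{Comm. Math. Phys.} 165 (1994).
\bibitem{Ne} C. M. Newman, Inequalities for Ising models and field theories which obey the Lee--Yang theorem, \emph{Comm. Math. Phys.} 41 (1975).
\bibitem{OA1} OpenAI, Exponential decay in two-dimensional classical $O(n)$ models, preprint (2026), github.com/openai/math.
\bibitem{OA2} OpenAI, Sharp mass bounds for the two-dimensional $O(4)$ model, preprint (2026), github.com/openai/math.
\bibitem{Pe} Y. R. Pei, The massive phase of the two-dimensional Heisenberg model is stable under small anisotropy, arXiv:2611.01532.
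\bibitem{PS} J. Piazza and H. Shen, Log-Sobolev inequality for 2D $\mathrm{SU}(N)$ lattice gauge theory at all couplings, arXiv:2610.35286.
\bibitem{Po} A. M. Polyakov, Interaction of Goldstone particles in two dimensions. Applications to ferromagnets and massive Yang--Mills fields, \emph{Phys. Lett. B} 59 (1975).
\bibitem{SZ} D. W. Stroock and B. Zegarli\'nski, The logarithmic Sobolev inequality for continuous spin systems on a lattice, \emph{J. Funct. Anal.} 104 (1992).
\bibitem{Wo} U. Wolff, Collective Monte Carlo updating for spin systems, \emph{Phys. Rev. Lett.} 62 (1989).
\bibitem{YZ} W. Ye and R. Zhu, Large $N$ limit of the Langevin dynamics for the spin $O(N)$ model, arXiv:2509.13817.
\end{thebibliography}

\end{document}
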